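\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\DeclareMathOperator{\mor}{\mathsf{Mor}}
\DeclareMathOperator{\quot}{\mathsf{Quot}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sff}{\mathsf{f}}

\begin{document}
\baselineskip=16pt

\title{Counting maps to an arbitrary Fano manifold}
\author{Claude}
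\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a polynomial factor, the actual number of maps of large degree from a fixed curve to a Fano manifold which send given points to general pluri-anticanonical divisors. The growth rate is that of the quantum period. It is therefore independent of the curve and invariant under deformations of the target. Nothing is assumed about the dimension of the space of maps. In particular, the virtual count of Marian and Sinha has the correct growth for every smooth hypersurface of index at least two in a Grassmannian, and is exponentially too large in index one.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex Fano manifold of dimension $n\geq 1$, and let $L$ be a very ample line bundle with
$$c_1(L)=m\,c_1(X),\qquad m\in\mathbb Q_{>0}.$$
Fix a smooth connected projective curve $C$ of genus $g$. Degrees of curves in $X$ are anticanonical unless stated otherwise, so that $\mor_e(C,X)$ has expected dimension $t=e+n(1-g)$. For general points $p_i\in C$ and general divisors $H_i\in|L|$, consider the scheme
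\begin{equation}\label{eq:problem}
\{F\in\mor_e(C,X)\ :\ F(p_i)\in H_i,\ \ 1\le i\le t\}.
\end{equation}
It may have components of large dimension. We call its reduced isolated points \emph{transverse solutions}, and denote their number by
$$\sN_e(C,X).$$
This is the degree of the closure of the locus of unobstructed maps in the Quot compactification given by $L$.

The virtual analogue of $\sN_e(C,X)$ can often be calculated. For a smooth hypersurface $X_\ell\subset G(r,N)$ of degree $\ell$, and maps of Pl\"ucker degree $d$ with $d\ell>2g-2$, Marian and Sinha \cite{MS} obtain
\begin{equation}\label{eq:MS}
\int_{[\quot_d(C,X_\ell)]^{vir}}a_1^{\,t}
=\ell^{\,d\ell-g+1}\Big(1-\frac{\ell}{N}\Big)^{g}\int_{[\quot_d(C,G(r,N))]^{vir}}a_1^{\,t+d\ell-g+1}.
\end{equation}
Here $a_1$ is the class of a Schubert divisor condition, and the right side is given by the Vafa--Intriligator formula. The comparison of virtual and actual counts has so far required special hypotheses.
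\begin{itemize}
\item For Grassmannians, the two agree in large degree \cite{B}.
\item For $\ell\le N-2$, the integral \eqref{eq:MS} is enumerative in large degree, provided that the spaces of maps have the expected dimension \cite{MS}. This holds for general hypersurfaces of index at least three in projective space \cite{RY,JLR}. It fails whenever $X_\ell$ contains a linear space of dimension $N-\ell$.
\item With point conditions, large degree enumerativity holds for homogeneous spaces and for hypersurfaces of low degree \cite{LP}, but not for all Fano manifolds \cite{BLLRST}.
\end{itemize}

We show that Gromov--Witten theory governs the actual count on \emph{every} Fano manifold. Recall the quantum period
$$\sG(z)=\sum_{e\ge0}\sG_e z^e,\qquad \sG_e=\sum_{c_1(X)\cdot\beta=e}\big\langle\psi^{e-2}[\mathrm{pt}]\big\rangle_{0,1,\beta}\quad(e\ge2),$$
with $\sG_0=1$ and $\sG_1=0$. Its growth rate
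$$T=\limsup_{e\to\infty}|e!\,\sG_e|^{1/e}$$
is the A-model conifold value of \cite{GHIKLS}. Let $\iota$ be the greatest common divisor of the degrees of free rational curves in $X$.

\begin{theorem}\label{thm:main}
For every Fano manifold $X$ and every curve $C$, there is a constant $A$ such that
$$e^{-A}\,(mT)^e\ \le\ \sN_e(C,X)\ \le\ e^{A}\,(mT)^e$$
for all large $e$ divisible by $\iota$. The upper bound holds for all large $e$.
\end{theorem}

The number $T$ is a positive eigenvalue of quantum multiplication by $c_1(X)$ at $q=1$. Thus the growth rate of the actual count is an algebraic number, which depends neither on $C$ nor on the position of $X$ in its deformation family.

In genus zero there is a bound in every degree. Let $\sB_e(\BP^1)$ be the number of maps $\BP^1\to X$ of degree $e$ which send $0$ to a general point of $X$, and $e$ general points to general divisors in $|L|$.

\begin{theorem}\label{thm:zero}
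For every Fano manifold and every $e\ge0$,
$$m^e\,e!\,\sG_e\ \le\ \sB_e(\BP^1)\ \le\ (mT)^e.$$
\end{theorem}

The upper bound is attained by $\BP^n$ whenever $n+1$ divides $e$. For hypersurfaces in Grassmannians, Theorem \ref{thm:main} takes the following form.

\begin{corollary}\label{cor:hyp}
Let $X_\ell\subset G(r,N)$ be any smooth hypersurface of degree $\ell<N$ and dimension at least three. Let $\mathsf n_d$ be the number of transverse solutions of Pl\"ucker degree $d$, for general Schubert divisors $H_i$. Set $\theta=\sin(\pi r/N)/\sin(\pi/N)$.
\begin{enumerate}
\item If $\ell\le N-2$, then $\mathsf n_d$ and the virtual count \eqref{eq:MS} both equal $(\ell^\ell\theta^N)^d\,d^{O(1)}$.
\item If $\ell=N-1$, the virtual count still grows like $(\ell^\ell\theta^N)^d$, whereas
$$\limsup_{d\to\infty}\mathsf n_d^{1/d}=\ell^\ell\theta^N-\ell!\binom{N-2}{r-1}.$$
\end{enumerate}
\end{corollary}

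We also obtain a universal bound for geometric Tevelev degrees.

\begin{corollary}\label{cor:tev}
The number of transverse maps $C\to X$ of degree $n(k+g-1)$ sending $k$ general points of $C$ to $k$ general points of $X$ is at most
$$k^{O(1)}\big(T^n/(-K_X)^n\big)^k.$$
\end{corollary}

\begin{remark}
Theorem \ref{thm:main} does not come from a comparison of $\sN_e(C,X)$ with the corresponding virtual invariant, which can be far larger. Take the toric fourfold $X=\BP_{\BP^3}(\CO\oplus\CO(3))$ studied in \cite{GHIKLS}. The eigenvalues of $c_1(X)\star$ are the numbers $4y^3+y^4+y^{-4}$ with $y^8+3y^7=1$. The positive root gives $T\approx4.87$, and the negative root gives approximately $-26.99$. For $g=1$ the stable map count is the trace of $(m\,c_1(X)\star)^e$. It alternates in sign and is exponentially larger than the actual count.
\end{remark}

\begin{remark}
We do not remove the polynomial factor, and we do not prove the expected dimension conjecture of \cite{MS}. It is natural to ask whether $\sN_e(C,X)/(mT)^e$ converges along the multiples of $\iota$.
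\end{remark}

\begin{remark}
The proof starts by identifying $\sG_e$ with a weighted degree of the space of based rational curves. This uses Givental's graph space \cite{Gi}, in the way Braverman \cite{Br} did for flag manifolds. Positivity of point descendants is studied through free curves in \cite{PD}, and we claim no novelty for the nonnegativity of $\sG_e$ or its formal consequences. The closest earlier enumerative statement is due to Mandel \cite{Ma}. When $X$ has a normal crossings anticanonical divisor, he interprets $e!\,\sG_e$ as a count of rational curves with all conditions imposed along that one divisor.

The upper bounds are obtained by attaching a rational curve of much larger degree to each solution. In positive genus this leads to the main technical result, Proposition \ref{prop:mult}, which bounds the degree of a family of maps from $C$ by degrees of families of rational curves. The analogous statement for dimensions is \cite[Theorem 1.1]{JLR}. Our argument combines the combs of \cite{GHS} with an auxiliary polynomial, as in transcendence theory.
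\end{remark}

\section{The quantum period as a degree}

\subsection{Weighted degrees}\label{sec:weights}
Let $\BA$ be an affine space whose coordinates have positive integer weights $w_1,\dots,w_M$. Set
$$\Pi=\prod_i w_i,\qquad \pi:\BC^M\to\BA,\quad \pi(\eta)=(\eta_i^{w_i})_i.$$
For an effective cycle $W$ of pure dimension, define $\mu(W)=\deg(\pi^*W)/\Pi$. We call $W$ a cone if it is invariant under the weighted scaling action. B\'ezout's theorem on $\BC^M$ gives the following.
\begin{itemize}
\item[(a)] A point has $\mu=1$. If $h_1,\dots,h_j$ are polynomials of weights at most $\delta_1,\dots,\delta_j$, then the components of $W\cap\{h_1=\dots=h_j=0\}$ of codimension $j$ in $W$ have total $\mu$ at most $\delta_1\cdots\delta_j\,\mu(W)$. In particular,
$$\deg W\le(\max w_i)^{\dim W}\mu(W).$$
\item[(b)] Let $W$ be an irreducible cone, and let $h$ be homogeneous of weight $\delta>0$ and nonzero on $W$. Then $\mu(W\cdot\operatorname{div}h)=\delta\,\mu(W)$. Hence $\mu(W)$ is the equivariant multiplicity of $W$ at the vertex. A homogeneous system of parameters of weight $\delta$ defines a finite map of degree $\delta^{\dim W}\mu(W)$.
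\end{itemize}

\subsection{Based rational curves}
Embed $X$ in the space $\BP(V)$ of lines in $V=H^0(X,L)^\vee$. Fix a very general point $x\in X$ and a vector $\hat x\in V$ above it. Every rational curve through $x$ is free \cite[II.3]{Ko}. Let
$$\BA_d=\{\hat x+y_1v+\dots+y_dv^d\ :\ y_j\in V\},$$
where the coordinates of $y_j$ have weight $j$. A map $\BP^1\to X$ of degree $e$ is \emph{based} if it sends $0$ to $x$. It is then given by a unique polynomial in $\BA_{me}$. The closure
$$Z_e\subset\BA_{me}$$
of the set of these polynomials is empty or a cone of pure dimension $e$.

Limits of based maps acquire base points. Let $Z(e',b,s)$ be the set of products
$$f(v)\prod_i(1-\zeta_iv)^{mb_i}\prod_{j=1}^s(1-\zeta_j'v).$$
Here $f$ is a based map of degree $e'$, the $\zeta_j'$ are arbitrary, and the $\zeta_i$ are nonzero. We require that a genus zero stable map of degree $b_i>0$ pass through $f(1/\zeta_i)$, and that $\sum b_i\le b$.

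\begin{lemma}\label{lem:dim}
We have $\dim Z(e',b,s)\le e'+b/2+s$.
\end{lemma}

\begin{proof}
Rational curves of degree one are not free, so they sweep out a closed subset which misses $x$. For given $f$, there are therefore finitely many choices of $\zeta_i$ when $b_i=1$. At most $b/2$ of the $b_i$ exceed one.
\end{proof}

\begin{proposition}\label{prop:period}
We have $\mu(Z_e)=\sG_e$. In particular $\sG_e\ge0$.
\end{proposition}

\begin{proof}
The cases $e\le1$ are clear. Let $\mathcal G$ be the space of genus zero stable maps to $X\times\BP^1$ of bidegree $(e,1)$ which have no vertical component over $0$ and take the value $x$ there. Its virtual dimension is $e$. Contracting the vertical components to base points gives a proper $\BC^*$-equivariant morphism $\mathcal G\to\BA_{me}$ \cite{Gi}.

On maps with irreducible domain, $\mathcal G$ is unobstructed and the morphism is an embedding. The other maps are sent into the sets $Z(e',e-e',0)$ with $e'<e$, which have dimension less than $e$. Hence the equivariant virtual class pushes forward to $[Z_e]$.

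The fixed locus consists of a constant section with one vertical curve over $\infty$. It is the fiber over $x$ of the space of one-pointed stable maps of degree $e$. If $\hbar$ is the weight of $T_\infty\BP^1$, its virtual normal bundle has Euler class $\hbar(\hbar-\psi)$. Virtual localization \cite{GP} now gives
$$\frac{\mu(Z_e)}{\hbar^{e}}=\sum_{c_1(X)\cdot\beta=e}\Big\langle\frac{[\mathrm{pt}]}{\hbar(\hbar-\psi)}\Big\rangle_{0,1,\beta}=\frac{\sG_e}{\hbar^e}.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:lower}
We have $\sB_e(\BP^1)=\deg Z_e\ge m^e\,e!\,\sG_e$.
\end{lemma}

\begin{proof}
The conditions $\lambda(f(q))=0$, for $\lambda\in V^\vee$ and $q\in\BC$, are hyperplanes without a common point in the projective closure of $\BA_{me}$. So $e$ general ones meet the closure of $Z_e$ only at honest maps, and they do so transversally by Bertini's theorem. This proves the equality.

We show by induction that $\deg W\ge m^jj!\,\mu(W)$ for every irreducible cone $W\subset Z_e$ of dimension $j$. This is clear for $j=0$. For $j>0$, let $\delta$ be the largest degree of a polynomial in $W$. Then $W$ is covered by sets $Z(e',b,0)$ with $m(e'+b)\le\delta$, so $\delta\ge mj$ by Lemma \ref{lem:dim}. Choose a coordinate of $y_\delta$ which is nonzero on $W$, and let $\sum n_iW_i$ be its divisor on $W$. By induction and (b),
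$$\deg W\ge\sum n_i\deg W_i\ge m^{j-1}(j-1)!\,\delta\,\mu(W)\ge m^jj!\,\mu(W).$$
Sum over the components of $Z_e$ and apply Proposition \ref{prop:period}.
\end{proof}

\section{Attaching rational curves}

\subsection{Based maps from $C$}\label{sec:based}
Fix $p\in C$ with a local coordinate $u$. Let $\mor_e^\circ(C)$ be the space of maps $F$ of degree $e$ with $F(p)=x$ and $H^1(F^*T_X(-p))=0$. It is smooth of dimension $e-ng$. Let $\sB_e(C)$ be the number of its points satisfying $e-ng$ general conditions $F(p_i)\in H_i$.

Transverse solutions persist when the conditions and $x$ are deformed. So $\sN_e(C,X)$ and $\sB_e(C)$ are at least the numbers of transverse solutions for any special choice of data. Moreover, any unobstructed map is a transverse solution for some conditions: choose successively a point where a remaining tangent vector does not vanish, and a divisor transverse to its value. Thus $\sB_e(C)>0$ whenever $\mor_e^\circ(C)$ is nonempty.

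Let $R_d=H^0(C,\CO(dp))$. Call $f\in V\otimes R_d$ \emph{normalized} if $u^df$ takes the value $\hat x$ at $p$. Expanding in $u$, we set
$$[f]_\tau=(u^df)(\tau v)\bmod v^{d+1}\ \in\BA_d.$$
The map $f\mapsto[f]_1$ is an affine linear embedding, since it records the polar part and the constant term of $f$.

Now take $d=me+2g$. For $F\in\mor_e^\circ(C)$, a section $\sigma$ of $\CO(dp)\otimes F^*L^{-1}$ gives an element $f=\sigma F$ of $V\otimes R_d$. This line bundle has degree $2g$, so the $\sigma$ for which $f$ is normalized form an affine space of dimension $g$. Let
$$W_e\subset\BA_d$$
be the closure of the set of the resulting points $[f]_1$. The pair $(F,\sigma)$ is determined by $[f]_1$, so $W_e$ has pure dimension $e-ng+g$. For $(C,p)=(\BP^1,0)$ with the standard coordinate, $W_e=Z_e$.

\subsection{The degeneration}\label{sec:degeneration}
Let $\CC\to\BA^1$ be the blowup of $C\times\BA^1$ at $(p,0)$, and let $\tau$ be the coordinate on the base. Then $\CC_0=C\cup P$, where $P\simeq\BP^1$ has coordinate $v=u/\tau$ and the node is at $v=\infty$. The proper transform $\tilde p$ of $p\times\BA^1$ meets $P$ at $v=0$.

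Choose generators $\xi_\alpha$ of $\CO(C\setminus p)$ whose pole orders $\kappa_\alpha$ generate the Weierstrass semigroup at $p$. We take them monic in $u^{-1}$. For each $i$ in the semigroup, let $\phi_i$ be a monomial in the $\xi_\alpha$ of pole order $i$. For $d_1\ge2g$ and $d=d_1+d_2$, the sections of
$$\CA=\CO_\CC(d_1\,\mathrm{pr}_C^*p+d_2\,\tilde p)$$
have the $\BC[\tau]$-basis
\begin{equation}\label{eq:basis}
\tau^{\max(i-d_1,0)}\phi_i,\qquad i\le d,
\end{equation}
compatibly with restriction to each fiber.

For $\sff\in V\otimes H^0(\CC_\tau,\CA)$ and $\tau\neq0$, put $f=\tau^{-d_2}\sff\in V\otimes R_d$. The $i$th basis element contributes
$$\tau^{\max(d_1-i,0)}\,v^{d-i}\,(1+O(\tau v))$$
to $[f]_\tau$. Hence $[f]_\tau$ is a polynomial of degree $O(d)$ in $\tau$ and the coordinates of $\sff$. Its value at $\tau=0$ is the restriction $\sff|_P$. We call $\sff$ normalized if this expression has constant term $\hat x$.

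\begin{lemma}\label{lem:glue}
There is a constant $b_0$ such that for all $e$ and $D$:
\begin{enumerate}
\item $\sB_e(C)\le\sN_e(C,X)\le\sum_{b=0}^{b_0}\sB_{e+b}(C)$;
\item $\sB_e(C)\,\sB_D(\BP^1)\le\sB_{e+D}(C)$;
\item $\sB_e(C)\,\sG_D\le d^{\,e-ng+g}\,\mu(W_{e+D})$, where $d=m(e+D)+2g$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a map $F=(F_C,F_P):\CC_0\to X$ with $F(\tilde p)=x$, there are exact sequences
\begin{gather*}
0\to F_C^*T_X(-p)\to F^*T_X(-\tilde p)\to F_P^*T_X(-1)\to0,\\
0\to F_P^*T_X(-2)\to F^*T_X(-\tilde p)\to F_C^*T_X\to0.
\end{gather*}
If the outer terms of either sequence have no $H^1$, the space of based maps from the fibers of $\CC$ is smooth over $\BA^1$ at $F$. Transverse conditions on the two components then give a transverse solution on $\CC_0$, which deforms to $\CC_\tau=C$.

(1) For the first inequality, impose at $p$ the conditions given by $n$ divisors meeting transversally at $x$. For the second, recall that any two points of $X$ are joined by a very free curve \cite[IV.3, V.2]{Ko}. By Noetherianity, its degree $b$ can be bounded by a constant $b_0$. Given a transverse solution $F_C$ of \eqref{eq:problem}, there is then a very free $F_P$ joining $x$ to $F_C(p)$ and satisfying $b-n$ general conditions on $P$ transversally. We use the same conditions for all $F_C$ with the same $b$, and apply the second sequence.

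(2) For general conditions on $C$, the points $y\in X$ admitting $\sB_e(C)$ transverse solutions with $F_C(p)=y$ form a dense open set. A general based map $F_P$ sends $\infty$ into this set. Apply the first sequence.

(3) We may assume that the left side is nonzero. Choose a homogeneous system of parameters $h_1,\dots,h_D$ for $Z_D$, of common weight $w$. For general constants $c_i$, the equations $h_i=c_i$ have $w^D\sG_D$ solutions in $Z_D$, and all are general based maps.

Take $d_1=me+2g$ and $d_2=mD$. Consider pairs $(F,\sigma)$ on the fibers of $\CC$, where $F$ is an unobstructed based map, $\sigma$ is a section of $\CA\otimes F^*L^{-1}$, and $\sff=\sigma F$ is normalized. Near the maps of degrees $(e,D)$ on $\CC_0$, these pairs form a smooth family of relative dimension $k=D+e-ng+g$. On it we have $k$ functions: the $h_i([f]_\tau)$, and $e-ng+g$ general evaluations $\lambda_j(\sff(p_j))$, with $\lambda_j\in V^\vee$ and $p_j\in C$.

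Set the $h_i$ equal to $c_i$, the first $e-ng$ evaluations equal to zero, and the last $g$ equal to general constants. The last equations determine $\sigma$ from $F$. As in (2), we find $w^D\sG_D\,\sB_e(C)$ isolated solutions on $\CC_0$. For general $\tau$, a general fiber of the $k$ functions on $W_{e+D}$ therefore has at least this many points. As polynomials in $[f]_1$, the first $D$ functions have weight $w$, and the others have weight at most $d$. We conclude by (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zero}]
The lower bound is Lemma \ref{lem:lower}. For the upper bound, assume $e>0$ and $\sB_e(\BP^1)>0$, so that $\sG_e>0$. In genus zero, Lemma \ref{lem:glue}(3) reads
$$(D+e)!\,\sG_{D+e}\ \ge\ \frac{\sB_e(\BP^1)}{m^e}\cdot\frac{(D+e)!}{D!\,(D+e)^e}\cdot D!\,\sG_D.$$
The middle factor tends to $1$ as $D\to\infty$. Iterating along the multiples of $e$ gives $T^e\ge\sB_e(\BP^1)/m^e$.
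\end{proof}

Since $X$ contains free curves, it follows that $T>0$. Theorem \ref{thm:zero} also gives
\begin{equation}\label{eq:upperG}
e!\,\sG_e\le T^e\quad\text{for all }e.
\end{equation}

\subsection{The lower bound in Theorem \ref{thm:main}}
We use Chen's theorem \cite[Theorem 1.3]{Chen} that the small quantum connection of a Fano manifold has unramified exponential type. That is, at its irregular singular point $z=\infty$, it is formally a direct sum of regular singular connections twisted by exponentials $\exp(\lambda z)$, $\lambda\in\BC$.

\begin{lemma}\label{lem:good}
The number $T$ is finite. There is a constant $A$ such that, for every large $y$, some integer $D\in[y-y^{3/4},y]$ satisfies $D!\,\sG_D\ge y^{-A}T^D$.
\end{lemma}

\begin{proof}
Up to a power of $z$, the function $\sG(z)$ is a coordinate of a solution of the quantum differential equation \cite{GGI}. Its minimal differential equation, of order $k$ say, therefore also has unramified exponential type. By the asymptotic existence theorem \cite{Wa}, this equation has a fundamental matrix $\Phi(z)z^B\exp(Uz)$ on the positive real axis. Here $U$ is diagonal, and $\Phi$ and $\Phi^{-1}$ have polynomial growth.

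So the vector $(\sG,\sG',\dots,\sG^{(k-1)})$ has norm $\exp(T'z)\,z^{O(1)}$ for some real $T'$. The coefficients of $\sG$ are nonnegative, so $\sG^{(j)}(z)\le j!\,\sG(z+1)$. It follows that $\sG(z)=\exp(T'z)\,z^{O(1)}$. The formula for the type of an entire function now shows that $T'=T$.

Putting $\lambda=Tz=y-\frac12y^{3/4}$, we obtain, for a constant $A'$,
$$\sum_D\frac{D!\,\sG_D}{T^D}\cdot\frac{\lambda^D\exp(-\lambda)}{D!}\ \ge\ y^{-A'}.$$
The first factor is at most $1$ by \eqref{eq:upperG}. The second is a Poisson distribution, whose mass outside $[y-y^{3/4},y]$ decays faster than every power of $y$. The lemma follows.
\end{proof}

The Laplace transform of the quantum differential equation shows that $\sum e!\,\sG_ez^e$ can be singular only at inverses of eigenvalues of $c_1(X)\star$. By Pringsheim's theorem it is singular at $1/T$. So $T$ is an eigenvalue, as stated in the introduction; compare \cite{GHIKLS}.

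Now set $\beta_e=\sB_e(\BP^1)/(mT)^e$. By Lemma \ref{lem:glue}(2), this sequence is supermultiplicative. It is positive for all multiples of $\iota$ beyond some $e_0$. For large $e$ divisible by $\iota$, apply Lemma \ref{lem:good} with $y=e-e_0$. Together with Lemma \ref{lem:lower}, this gives
$$\beta_e\ge e^{-A}\beta_{e-D},\qquad e_0\le e-D\le e^{4/5},\qquad \iota\mid D.$$
By induction, $\beta_e\ge c\,e^{-5A}$ for some $c>0$.

Composing a cover $C\to\BP^1$ of large degree with a very free curve shows that $\sB_{e_1}(C)>0$ for some multiple $e_1$ of $\iota$. Lemma \ref{lem:glue} then gives
$$\sN_e(C,X)\ge\sB_e(C)\ge\sB_{e-e_1}(\BP^1).$$
This proves the lower bound.

\section{A multiplicity estimate}

To use Lemma \ref{lem:glue}(3) in positive genus, we must bound $\mu(W_E)$. The proof of Proposition \ref{prop:period} is not available, because maps from $C$ through a very general point can be obstructed. We prove instead:

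\begin{proposition}\label{prop:mult}
There is a constant $A$ such that, for all large $E$,
$$\mu(W_E)\le E^A\sum_{|E'-E|\le A}\sG_{E'}.$$
\end{proposition}

We degenerate $W_E$ by letting $\tau\to0$ and cut the family down to a curve. The limiting maps may be singular points of their moduli space. After attaching a bounded number of rational teeth, they lie in a family with reduced central fiber, where we can count polynomials vanishing to high order.

\subsection{Two lemmas}

\begin{lemma}\label{lem:poly}
Let $Y\subset\BC^K$ be a scheme defined by equations of degree at most $\delta$.
\begin{enumerate}
\item If $y$ is a reduced isolated point of $Y$, some polynomial of degree at most $K\delta$ vanishes at all other points of $Y$, but not at $y$.
\item Let $\tau$ be one of the coordinates. Let $S$ be a union of irreducible components of $Y\cap\{\tau=0\}$, of dimension at most $s$, at whose generic points $\tau:Y\to\BA^1$ is smooth. Then vanishing on $Y$ to order greater than $\Delta$ at these generic points imposes at most
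$$(\Delta+1)(K\delta\Delta+\Delta+1)^s\deg S$$
linear conditions on polynomials of degree at most $\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $K$ of the equations with independent differentials at $y$. In coordinates $z_j$ centered at $y$, write them as $\sum_jh_{ij}z_j$. Then $\det(h_{ij})$ has the required property.

(2) We may assume that $S$ is irreducible. Cramer's rule gives a vector field $\partial$ with polynomial coefficients of degree at most $K\delta$, which is tangent to $Y$ near the generic point of $S$ and satisfies $\partial\tau\neq0$ there. A polynomial $Q$ vanishes to order greater than $\Delta$ if and only if $\partial^jQ|_S=0$ for $0\le j\le\Delta$. Each $\partial^jQ$ has degree at most $\Delta+K\delta\Delta$. By \cite{Cha}, the polynomials of degree at most $i$ restrict to a space of dimension at most $\binom{i+s}{s}\deg S\le(i+1)^s\deg S$ on $S$.
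\end{proof}

We use the notation $[h]_\tau$ also for arbitrary scalar functions $h\in R_d$.

\begin{lemma}\label{lem:hurwitz}
Fix $d$. Let $h_i\in R_d$, and let $\tau_i\to0$ with $\tau_i\ne0$.
\begin{enumerate}
\item If $[h_i]_{\tau_i}$ converges, then $(u^dh_i)(\tau_iv)$ converges to the same polynomial, uniformly on compact subsets of $\BC$.
\item If the functions $(u^dh_i)(\tau_iv)$ equal $1$ at $v=0$ and have no zeros in a fixed disc around $v=0$, then $[h_i]_{\tau_i}$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the coefficients of $[h_i]_1$ are $O(|\tau_i|^{-d})$. They determine $h_i$ linearly, so the terms of order greater than $d$ contribute $O(|\tau_i|)$.

If (2) fails, divide by the norm of $[h_i]_{\tau_i}$ and pass to a subsequence. By (1), the limit is a nonzero polynomial vanishing at $0$. This contradicts Hurwitz's theorem.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mult}}
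Below, \emph{bounded} means bounded independently of $E$. We may assume that $W=W_E$ is nonempty. Write
$$k=\dim W=E-ng+g,\qquad d=mE+2g.$$
We use the notation $M$, $w_i$, $\Pi$, $\pi$ of Section \ref{sec:weights} for $\BA=\BA_d$, and set $\nu=\Pi\,\mu(W)$. Note that $M=O(E)$.

\medskip\noindent\emph{Step 1: cutting down to a curve.}
Let $\CW\subset\BA\times\BA^1$ be the closure of the set of points $([f]_\tau,\tau)$ with $[f]_1\in W$. Giving $\tau$ weight one, it is a cone with $\mu(\CW)=\mu(W)$. Its fiber $\CW_0$ has dimension $k$. Choose an affine subspace $\Lambda\subset\BC^M$ of codimension $k$ whose linear part meets $\pi^{-1}\CW_0$ only at the origin. Let $\pi_c=\pi+c$, with $c$ very general.

By Kleiman's theorem \cite{Kl}, $\pi_c:\Lambda\to\BA$ is in general position with respect to any countable collection of varieties over $\BA$ chosen independently of $c$. The fiber products have the expected dimension, and they inherit smoothness and reducedness. Their generic points lie over prescribed dense open sets. We use this for all the spaces below. Put
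$$\Gamma=\{(\eta,\tau)\in\Lambda\times\BA^1\ :\ (\pi_c(\eta),\tau)\in\CW\}.$$

Consider the ordinary cone of points $(\eta_0,\eta,\tau)$ with $\big((\eta_i^{w_i}+c_i\eta_0^{w_i})_i,\tau\big)\in\CW$. It has dimension $k+2$ and degree $\nu$. The functions $\eta_0,\tau$ and the $k$ homogenized equations of $\Lambda$ form a linear system of parameters on it. Hence $\Gamma$ is a curve, finite over the $\tau$-line, and $|\eta|=O(1+|\tau|)$ on $\Gamma$. By transversality, the fiber $\Gamma_1$ consists of $\nu$ points lying over general points of $W$. We record:
\begin{itemize}
\item[$(*)$] If a polynomial $Q(\eta)$ of degree at most $\Delta$ is $O(\tau^{\Delta+1})$ on every branch of $\Gamma$ over $\tau=0$, then $Q$ vanishes on $\Gamma$.
\end{itemize}
Indeed, $Q/\tau^{\Delta+1}$ is regular on the normalization of $\Gamma$ and tends to zero at infinity.

\medskip\noindent\emph{Step 2: polynomials on $\Gamma_1$.}
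Embed $C\setminus p$ in affine space by the $\xi_\alpha$. Consider the following equations in $\eta$ and $q_1,\dots,q_{2g}\in C\setminus p$:
\begin{itemize}
\item $\eta\in\Lambda$, and $\pi_c(\eta)=[f]_1$ for some $f\in V\otimes R_d$;
\item $f$ satisfies the homogeneous equations of $X$, and $f(q_j)=0$ for all $j$.
\end{itemize}
Since $f$ is an affine linear function of $\pi_c(\eta)$, these are equations of degree $O(E)$ in $O(E)$ variables.

At a general point of $W$, the section $\sigma$ has $2g$ distinct zeros $q_j$. Near such a point, dividing $f$ by the divisor $\sum q_j$ identifies the scheme of tuples $(f,q)$ with an \'etale cover of the space of pairs $(F,\sigma)$. So every point of $\Gamma_1$ lifts to a reduced isolated solution.

By Lemma \ref{lem:poly}(1), the polynomials in $(\eta,q)$ of degree at most some $\Delta=O(E^2)$ give all functions on $\nu$ such lifts. The number of $q$-variables is bounded. Therefore
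\begin{equation}\label{eq:rank}
\dim\{Q|_{\Gamma_1}\ :\ Q\in\BC[\eta],\ \deg Q\le\Delta\}\ \ge\ \nu/E^{O(1)}.
\end{equation}

\medskip\noindent\emph{Step 3: the limit along a branch.}
Fix a branch of $\Gamma$ over $\tau=0$. Away from its center, $\pi_c(\eta)=[f]_\tau$ with $f=\sigma F$. After a finite base change, the zeros of $\sigma$ extend to sections of $\CC$. The graphs of the maps $F$ then have a stable limit $\Sigma\to X\times\CC_0$; let $\overline F:\Sigma\to X$ be its first component. The curve $\Sigma$ consists of $C$, $P$, a possibly empty chain joining them, and some rational trees.

Apply Lemma \ref{lem:hurwitz}(1) and Hurwitz's theorem to $\lambda(f)$, for general $\lambda\in V^\vee$. The limit of $[f]_\tau$ has constant term $\hat x$. So no tree is attached at $\tilde p$, and no zero of $\sigma$ tends to $\tilde p$. Comparing zeros also shows that this limit lies in $Z(E_P,E-E_P,2g)$, where $E_P$ is the degree of $\overline F|_P$.

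Since $\pi_c(\Lambda)$ meets this set, its dimension is at least $k$. Lemma \ref{lem:dim} gives
$$E-E_P\le2(n+1)g.$$
Thus the part of $\overline F$ outside $P$ varies in a bounded family. As $\overline F|_P$ is free, the obstruction space
$$\mathsf{Ob}=H^1(\Sigma,\overline F^*T_X(-\tilde p))$$
has bounded dimension.

\medskip\noindent\emph{Step 4: attaching teeth.}
We use the comb construction of \cite{GHS}. Attach a free rational curve at a smooth point $o\neq\tilde p$ of $\Sigma$, with tangent vector $\mathsf v\in T_{\overline F(o)}X$. This leaves $\mathsf{Ob}$ unchanged. The first order smoothing of the new node is obstructed by the functional $\omega\mapsto\langle\omega(o),\mathsf v\rangle$ on
$$\mathsf{Ob}^\vee=H^0(\Sigma,\overline F^*\Omega_X\otimes\omega_\Sigma(\tilde p)).$$
At every point of $X$, the tangent vectors of very free curves of degree at most $b_0$ span the tangent space. We can therefore attach two disjoint sets of such teeth, each of which gives a basis of $\mathsf{Ob}$. Since the teeth are free, they extend along the branch, attached at sections $o_i$. The resulting stable maps have degree $E^+=E+O(1)$.

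Let $\CM\to\BA^1$ be a neighborhood of the central comb in the stack of stable maps to the fibers $X\times\CC_\tau$ which are isomorphisms over a neighborhood of $\tilde p$ and send $\tilde p$ to $x$. The deformation space of the domain together with its map to $\CC$ is smooth. On it, $\tau$ is a unit times the product of the smoothing parameters of the nodes separating $C$ from $P$.

The smoothing parameters of either set of teeth map isomorphically to $\mathsf{Ob}$. So $\CM$ is smooth, and after omitting either set, the remaining smoothing parameters are part of a coordinate system. Consequently the divisor $\CM_0$ is reduced, and the general point of each of its components has domain $\CC_0$. At such a point, $\CM_0$ is the space of based maps from $\CC_0$. It is smooth of the expected dimension, so $H^1(F^*T_X(-\tilde p))=0$ there. The degree of $F$ on $C$ is bounded.

\medskip\noindent\emph{Step 5: extending the coordinates.}
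The teeth introduce base points, which we must divide out to recover $[f]_\tau$. Fix once and for all a monic $\xi\in\CO(C\setminus p)$ of pole order $\kappa\ge2g+1$. For $\gamma\in\BC^a$, put
$$\chi_\gamma=\prod_{i=1}^a(\xi-\tau^{-\kappa}\gamma_i).$$
Along the branch, choose $\gamma$ as follows. For a tooth of $L$-degree $\delta_i$ attached at $o_i$, take $\delta_i$ entries equal to $\tau^\kappa\xi(o_i)$. These stay finite, since $\tau^\kappa\xi$ is regular on $\CC\setminus\tilde p$. Take one more entry equal to $\tau^\kappa$ times a general constant.

After a further base change, the zero divisor of $\sigma\chi_\gamma$ is $\sum\delta_io_i+\sum_{j=1}^sq_j$, where the $q_j$ are sections of $\CC\setminus\tilde p$. Among them are $\kappa$ constant sections at distinct points of $C\setminus p$. The numbers $a$ and $s$ are bounded. Let
$$d^+=d+a\kappa=mE^++s.$$
Define
$$\CN\subset\big(\CM\times_{\BA^1}(\CC\setminus\tilde p)\times_{\BA^1}\dots\times_{\BA^1}(\CC\setminus\tilde p)\big)\times\BC^a$$
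as the locus of $(F,q_1,\dots,q_s,\gamma)$ for which the image in $C$ of the divisor class $F^*L+\sum q_j$ is $d^+p$. The branch lifts to $\CN$, and we work near its center.

The ambient fiber product is a local complete intersection, flat over $\BA^1$, smooth for $\tau\ne0$, and with reduced central fiber. The defining condition can be solved for $g$ of the $\kappa$ distinguished points, since the Abel--Jacobi map is submersive there. Hence $\CN$ has the same properties. In particular it is normal.

At the general point of a component of $\CN_0$, the map $F$ is as at the end of Step 4. The $q_j$ are then distinct smooth points of $\CC_0$, since the distinguished ones move in a very ample linear system and the others move freely. We call points of $\CN_0$ of this form \emph{standard}.

For $\tau\neq0$, contracting the rational trees to base points gives a normalized $f^+\in V\otimes R_{d^+}$. Explicitly, if $\lambda(\hat x)=1$, then $\lambda(f^+)$ is the monic function whose zeros are those of $\lambda$ on the component $C$, the points $q_j$, and the attaching points of the trees, counted with their $L$-degrees. These zeros stay away from $\tilde p$. So $[f^+]_\tau$ is locally bounded by Lemma \ref{lem:hurwitz}(2), and it extends across $\tau=0$ by normality. We obtain a morphism
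$$\rho:\CN\to\BA,\qquad \rho=\frac{(u^{d^+}f^+)(\tau v)}{(u^{a\kappa}\chi_\gamma)(\tau v)}\bmod v^{d+1}.$$
The denominator has constant term $1$, and its coefficients are polynomials in $\tau$ and $\gamma$. Along the branch $f^+=f\chi_\gamma$, so that
$$\rho=[f]_\tau=\pi_c(\eta).$$

There are boundedly many types $(E^+,s,a)$. For each type, now let $\CN$ be the union of all open sets with the properties just established. This does not depend on $c$. By general position,
$$\CN_\Lambda=\{(\mathsf p,\eta)\in\CN\times\Lambda\ :\ \rho(\mathsf p)=\pi_c(\eta)\}$$
has bounded dimension and is flat over $\BA^1$. Its central fiber is reduced, and has standard generic points. Every branch of $\Gamma$ over $\tau=0$ lifts to one of the $\CN_\Lambda$, with the same $\eta$ and $\tau$.

Suppose that $Q(\eta)$ has degree at most $\Delta$, and vanishes to order greater than $\Delta$ at the generic points of all these central fibers. Since the fibers are reduced, we can divide $Q$ by $\tau$ repeatedly, and find that it is divisible by $\tau^{\Delta+1}$ on each $\CN_\Lambda$. By $(*)$, it vanishes on $\Gamma_1$. So the left side of \eqref{eq:rank} is at most the number of conditions imposed by this vanishing.

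\medskip\noindent\emph{Step 6: counting the conditions.}
Consider the standard points with a given degree $E'$ of $F|_P$, and a given set of $s'$ points $q_j$ on $P$. There are boundedly many cases, and $E'=E+O(1)$. Let $d_1$ and $d_2$ be the degrees of $F^*L(\sum q_j)$ on $C$ and $P$. Then $d_1$ is bounded and exceeds $2g$.

Near these points, $F^*L(\sum q_j)$ is the line bundle $\CA$ of Section \ref{sec:degeneration}. As in Step 2, $\CN_\Lambda$ is locally isomorphic there to the scheme $Y$ of tuples $(\tau,\sff,q,\gamma,\eta)$ such that:
\begin{itemize}
\item $\sff\in V\otimes H^0(\CC_\tau,\CA)$ is normalized and satisfies the equations of $X$;
\item $\sff(q_j)=0$ for all $j$;
\item $\eta\in\Lambda$ and $\rho=\pi_c(\eta)$.
\end{itemize}
For $\sff$ we use the coordinates given by the basis \eqref{eq:basis}. For a point $q_j$ near $C\setminus p$ we use the coordinates $\xi_\alpha$. For a point near $P\setminus\{0,\infty\}$ we use $\tau^{\kappa_\alpha}\xi_\alpha$, and $\tau^{d_1}\sff$ is a polynomial in these and $\tau$. Then $Y$ is defined by equations of degree $O(E)$ in $O(E)$ variables.

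Let $S\subset Y\cap\{\tau=0\}$ be the union of the components under consideration. The map $\tau$ is smooth at their generic points. We claim that
\begin{equation}\label{eq:degS}
\deg S\le E^{O(1)}\,\Pi\,\sG_{E'}.
\end{equation}
At a general point of $S$ we have
$$\sff|_P=f_P\prod_{j=1}^{s'}(1-\zeta_jv),\qquad \rho=\frac{\sff|_P}{\prod_i(1-\gamma_iv^\kappa)}\bmod v^{d+1},$$
with $f_P\in Z_{E'}$. Give the $\zeta_j$ and $\eta_i$ weight $1$, and the $\gamma_i$ weight $\kappa$. In the cone
$$Z_{E'}\times\BC^{s'}_\zeta\times\BC^a_\gamma\times\BC^M_\eta,$$
which has $\mu\le\sG_{E'}$ by Proposition \ref{prop:period}, let $S'$ be defined by $\rho=\pi_c(\eta)$ and $\eta\in\Lambda$. These are $M$ equations of weights $w_1,\dots,w_M$, and $k$ equations of weight one. By general position, $S'$ has the expected dimension, which is bounded. By (a),
$$\mu(S')\le\Pi\,\sG_{E'},\qquad\deg S'\le E^{O(1)}\,\Pi\,\sG_{E'}.$$

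A point of $S'$ determines $\eta$, $\gamma$ and $\sff|_P$ by polynomials of bounded degree. The remaining coordinates on $Y\cap\{\tau=0\}$ are those of the $q_j$ and the coefficients of the $\phi_i$ with $i<d_1$. They are bounded in number. Hence $S$ lies in a closed set $S''\subset\{\tau=0\}$ of bounded dimension and of degree at most $E^{O(1)}\,\Pi\,\sG_{E'}$. Since $S$ is a union of components of $S''\cap Y$, B\'ezout's theorem gives \eqref{eq:degS}.

Lemma \ref{lem:poly}(2) now bounds the number of conditions at the end of Step 5 by $E^{O(1)}\,\Pi\sum_{E'}\sG_{E'}$. Comparing with \eqref{eq:rank}, and using $\nu=\Pi\,\mu(W)$, proves the proposition.\qed

\subsection{The upper bound in Theorem \ref{thm:main}}
For large $e$, choose $D$ by Lemma \ref{lem:good} with $y=e^2$, and put $E=e+D$. Proposition \ref{prop:mult} and \eqref{eq:upperG} give
$$\mu(W_E)\le e^{O(1)}\,T^E/E!.$$
By Lemma \ref{lem:glue}(3),
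$$\sB_e(C)\ \le\ e^{O(1)}\,(mE+2g)^e\,\frac{T^E}{E!}\cdot\frac{D!}{T^D}\ \le\ e^{O(1)}\,T^e\Big(\frac{mE+2g}{D}\Big)^e.$$
Since $D\sim e^2$, the last fraction is $m(1+O(1/e))$. Thus $\sB_e(C)\le e^{O(1)}(mT)^e$. Lemma \ref{lem:glue}(1) completes the proof of Theorem \ref{thm:main}.\qed

\section{Hypersurfaces in Grassmannians and Tevelev degrees}

\begin{proof}[Proof of Corollary \ref{cor:hyp}]
Take $L=\CO(1)$, so that $m=1/(N-\ell)$ and $e=(N-\ell)d$. General Schubert conditions miss the boundary of the unobstructed locus in the space of quasimaps to Pl\"ucker space, because the corresponding divisors have no common point. They are transverse on that locus by Kleiman's theorem. They therefore compute its degree, and $\mathsf n_d=\sN_e(C,X_\ell)$.

Let $\sG'_e$ be the period coefficients of $G(r,N)$. Their growth rate is $N\theta$ \cite{GGI}, and $\sG'_N=\binom{N-2}{r-1}$ is the degree of the Segre variety of lines through a point. The quantum Lefschetz theorem \cite{CG} gives the period of $X_\ell$:
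$$\sG(z)=\exp(-cz)\sum_{d\ge0}(\ell d)!\;\sG'_{Nd}\;z^{(N-\ell)d}.$$
Here $c=0$ for $\ell\le N-2$, and $c=\ell!\,\sG'_N$ for $\ell=N-1$. Both $\sG$ and the sum have nonnegative coefficients, so their types can be read off on the positive real axis. Stirling's formula yields
$$\Big(\frac{T+c}{N-\ell}\Big)^{N-\ell}=\ell^\ell\theta^N.$$
If $\ell\le N-2$, then $\sG_{N-\ell}>0$, so $\iota=N-\ell$ by Proposition \ref{prop:period}. Both statements about $\mathsf n_d$ now follow from Theorem \ref{thm:main}.

Finally, the Vafa--Intriligator formula writes the integral on the right side of \eqref{eq:MS} as a sum over sets of $r$ distinct $N$th roots of unity. Up to a common sign, each term is $(\zeta_1+\dots+\zeta_r)^{Nd}$ times a factor independent of $d$. The maximum $\theta$ of $|\zeta_1+\dots+\zeta_r|$ is attained exactly by the $N$ sets of consecutive roots. These differ by rotations, and contribute equal nonzero terms. The integral is nonnegative for large $d$ by \cite{B}. So \eqref{eq:MS} is asymptotic to a positive constant times $(\ell^\ell\theta^N)^d$.
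\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tev}]
For $e=n(k+g-1)$ we have $t=nk$. At each of the $k$ points of $C$, impose $n$ general divisors in $|L|$. They meet transversally in $m^n(-K_X)^n$ general points of $X$. Hence $(m^n(-K_X)^n)^k$ times the number in question is at most $\sN_e(C,X)$. We conclude by Theorem \ref{thm:main}.
\end{proof}

\end{document}
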